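\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorintro}{Theorem}
\renewcommand{\thetheorintro}{\Alph{theorintro}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\ai}{\hat{\iota}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{Im}

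\title{Torelli's theorem for arbitrary Riemann surfaces of infinite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Riemann surface of infinite genus without planar ends is determined by its first homology, together with the intersection form and the extremal lengths of the homology classes. Nothing is assumed about its geometry or its ideal boundary. If planar ends are allowed, the surface is determined up to totally disconnected sets of measure zero.
\end{abstract}

\maketitle

\section{Introduction}

Which isomorphisms between homology groups of surfaces come from maps between the surfaces? For homeomorphisms of a surface of infinite type, this was answered by Fanoni, Hensel and Vlamis \cite{FHV}. In the case of the Loch Ness monster, the surface with one end and infinite genus, they proved that the mapping class group maps onto the group $\Sp(\N;\Z)$ of all automorphisms preserving the algebraic intersection form $\ai$.

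For closed surfaces, surjectivity onto the symplectic group is one half of the classical picture. The other half is Torelli's theorem \cite{Tor13,And58}: a complex structure puts a quadratic form on homology, and this form and $\ai$ determine the complex structure. In this article we prove the second half in infinite genus.

The quadratic form makes sense on any Riemann surface $X$. For $c\in H_1(X;\Z)$, set
\[
q_X(c)=\sup\Big\{\Big(\int_c\alpha\Big)^2 \;\Big|\; \alpha \text{ a closed real $1$-form with } \int_X\alpha\wedge*\alpha\le 1\Big\}.
\]
By a theorem of Accola \cite{Acc60}, this is the \emph{extremal length} of the class $c$. If $X$ is closed, then $q_X$ and $\ai$ carry the same information as the period matrix.

\begin{theorintro}\label{monster}
Let $X$ and $Y$ be Riemann surfaces homeomorphic to the Loch Ness monster. An isomorphism $\phi\colon H_1(X;\Z)\to H_1(Y;\Z)$ preserves $\ai$ and extremal length if and only if $\phi$ or $-\phi$ is induced by a biholomorphism.
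\end{theorintro}

So $X\mapsto q_X$ embeds the moduli space of all complex structures on the Loch Ness monster into the set of $\Sp(\N;\Z)$-orbits of quadratic forms. The stabilizer of $q_X$ is generated by $-\mathrm{id}$ and the conformal automorphisms of $X$.

For other topological types, the statement has to allow for planar ends and for \emph{isotropic} classes, that is, classes having zero intersection with all others. Our main result is the following.

\begin{theorintro}\label{mainthm}
Let $X$ and $Y$ be Riemann surfaces of infinite genus, and let $\phi\colon H_1(X;\Z)\to H_1(Y;\Z)$ be an isomorphism preserving $\ai$ and extremal length. After replacing $\phi$ by $-\phi$ if necessary, the following hold.
\begin{enumerate}[i)]
\item The surfaces $X$ and $Y$ are open subsets of one Riemann surface $Z$, their complements are totally disconnected and have measure zero, and $c-\phi(c)$ is isotropic in $Z$ for every $c\in H_1(X;\Z)$.
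\item If $X$ and $Y$ have no planar ends, there is a biholomorphism $X\to Y$ which induces $\phi$ modulo isotropic classes.
\end{enumerate}
\end{theorintro}

The complex structures are arbitrary. They need not be parabolic, they may have free boundary, and they may extend to larger Riemann surfaces. For instance, Theorem~\ref{monster} distinguishes two non-isomorphic monsters even if one is obtained from the other by cutting along a ray. Note also that $\phi$ is not required to preserve the homology end filtration of \cite{FHV}. In ii), the homeomorphism between the spaces of ends is part of the conclusion.

\smallskip
The closest earlier result known to us is the Torelli theorem of Feldman, Kn\"orrer and Trubowitz \cite{FKT03}. It concerns a class of parabolic surfaces glued from a compact piece, finitely many planar sheets, and handles whose sizes decay at a prescribed rate. Their hypotheses make the theta series converge, as it does for the Hill surfaces of McKean and Trubowitz \cite{MT78}. The series already diverges for an infinite cyclic cover of a closed surface of genus at least two, so in general a substitute is needed.

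The first step of our proof provides one. From $\ai$ and $q_X$ alone we build a probability measure on the compact group $H^1(X;\R/\Z)$. Its Radon--Nikodym derivatives under translations extend to a random entire function $\tau$. We show that $\tau$ is a martingale limit of ratios of theta functions of closed surfaces, so that it satisfies Fay's trisecant identity along $X$ (Proposition~\ref{prop:fay}).

In the setting of Theorem~\ref{mainthm}, one function therefore satisfies Fay's identity along both $X$ and $Y$. The second step plays the two identities against each other. This produces a meromorphic section of a line bundle on $X\times Y$ whose Chern class is $\ai$. Its divisor contains the graph of a biholomorphism between open subsets of $X$ and $Y$ (Proposition~\ref{prop:graph}). The last step shows that these open subsets have negligible complements.

We use the classical theory of theta functions and of doubles as found in \cite{Fay73,Mum84,SS54}. The description of theta functions by lattices of commuting Weyl operators, which lies behind Lemma~\ref{lem:measure}, is also classical; see \cite{Car66}.

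\subsection{Necessity of the conditions}
Each ambiguity in Theorem~\ref{mainthm} does occur. The sign is needed because $-\mathrm{id}$ preserves $\ai$ and $q_X$ on every surface.

Isotropic classes on a parabolic surface have extremal length zero (Remark~\ref{rmk:hodge}). Take a parabolic structure without automorphisms on Jacob's ladder, and the automorphism $\phi_2$ of \cite[Section 1.1]{FHV}, which negates the separating basis vector and fixes the others. It preserves $\ai$ and $q_X$, but neither $\phi_2$ nor $-\phi_2$ is induced by a biholomorphism.

Finally, closed square-integrable forms remain closed across a puncture. So $q_X$ does not see where the punctures of $X$ are, and ii) fails if planar ends are allowed. We do not determine exactly which totally disconnected sets are invisible to $q_X$, and we do not treat surfaces of finite genus.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects facts on harmonic forms. The function $\tau$ is constructed in Section~\ref{sec:theta}. In Section~\ref{sec:two} we compare two surfaces which share it, and in Section~\ref{sec:proof} we prove Theorems~\ref{monster} and~\ref{mainthm}. The appendix derives what we need from the theory of closed surfaces.

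\section{Preliminaries}\label{sec:prelim}

Riemann surfaces are connected and have no boundary. An end is \emph{planar} if it has a neighborhood of genus zero.

\subsection{Square-integrable forms}
Let $X$ be a Riemann surface. We write $\Gamma=\Gamma(X)$ for the Hilbert space of real square-integrable $1$-forms, with inner product $(\alpha,\beta)=\int\alpha\wedge*\beta$. This product is extended to complex forms \emph{bilinearly}. Let $\Gamma_c$ and $\Gamma_e$ be the subspaces of closed and of exact forms. Let $\Gamma_{c0}$ be the closure of the smooth closed forms with compact support, and $\Gamma_{e0}$ the closure of $\{dg\mid g\in C_c^\infty(X)\}$. We have the orthogonal decompositions $\Gamma=\Gamma_c\oplus*\Gamma_{e0}=\Gamma_e\oplus*\Gamma_{c0}$; see \cite[Chapter V]{AS60}.

Let $\HH$ be the orthogonal complement of $\Gamma_e$ in $\Gamma_c$, and $\Pi$ the projection onto it. Then
\begin{equation}\label{eq:decomp}
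\Gamma=\Gamma_e\oplus\HH\oplus*\Gamma_{e0},\qquad *\HH\subset\Gamma_{c0}.
\end{equation}
A form in $\HH$ is harmonic, and it is the unique form of least norm among the closed forms with its periods. The operator $Ju=\Pi(*u)$ is a skew-adjoint contraction of $\HH$.

For $c\in H_1(X;\Z)$, let $\sigma_c$ be a smooth closed form with compact support which is Poincar\'e dual to $c$. The period of $\alpha\in\Gamma_c$ over $c$ is $\alpha(c)=\int\alpha\wedge\sigma_c$, and $\sigma_c(d)=\ai(c,d)$. The form $u_c=\Pi(-*\sigma_c)$ satisfies $(\alpha,u_c)=\alpha(c)$ for all $\alpha\in\Gamma_c$, so $q(c)=\|u_c\|^2$. We write $q(c,d)=(u_c,u_d)$. Since $*u_c-\sigma_c\in\Gamma_{e0}$, the form $w_c=Ju_c$ equals $\Pi\sigma_c$.

Taking periods, we regard $\HH$ as a subspace of $\Hom(H_1(X;\Z),\R)$. Then
\[
u_c=q(c,\cdot),\qquad w_c=\ai(c,\cdot),
\]
and the $u_c$ span a dense subspace. Hence \emph{the space $\HH$, its inner product and the operator $J$ depend only on $q$ and $\ai$.}

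\begin{rmk}\label{rmk:hodge}
Suppose that every harmonic function on $X$ with finite Dirichlet integral is constant, as is the case if $X$ is parabolic. Then $u_c+i*u_c$ is the only square-integrable holomorphic form whose periods have imaginary part $\ai(c,\cdot)$. So isotropic classes have extremal length zero, and $q$ is determined by $\ai$ and the space of periods of square-integrable holomorphic forms. For such surfaces, Theorem~\ref{mainthm} can thus be phrased in terms of Hodge structures.
\end{rmk}

\subsection{The Abel map}
Let $V=\HH\otimes\C$, and let $\tX$ be the universal cover of $X$, with a base point $x_0$. The \emph{Abel map} is the holomorphic map $A\colon\tX\to V$ given by
\[
(A(x),u)=\frac i2\int_{x_0}^x(u+i*u),\qquad u\in V.
\]
If $\gamma$ is a deck transformation with homology class $c$, then
\[
A(\gamma x)=A(x)+\lambda_c,\qquad\text{where }\lambda_c=\tfrac12(w_c+iu_c).
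\]
Let $V_0$ be the closed complex span of the vectors $\lambda_c$.

\begin{lemma}\label{lem:span}
The Abel map takes values in $V_0$. If $V_0\ne V$, there is a non-zero $u\in\HH$ with $\|Ju\|=\|u\|$.
\end{lemma}

\begin{proof}
Let $\eta\in V$ satisfy $(\lambda_c,\eta)=0$ for all $c$. Then $\eta^{1,0}=\frac12(\eta+i*\eta)$ has no periods. So $\eta^{0,1}$ is closed and has the periods of $\eta$, and minimality of $\|\eta\|$ forces $\eta^{1,0}=0$. Hence $(A(x),\eta)=0$ for all $x$, which proves the first claim. Moreover $*\eta=i\eta$. So if $\eta\neq0$, its real part $u$ is non-zero and $*u\in\HH$.
\end{proof}

\subsection{Exhaustions and the prime form}\label{sec:exh}
From now on $X$ has infinite genus, and we identify $\tX$ with the unit disk. Fix an exhaustion $X_1\subset X_2\subset\cdots$ by relatively compact domains of positive genus with analytic boundary, such that no component of $X\ssm X_n$ is compact. The inclusions are injective on $\pi_1$ and on $H_1$. We may assume that the universal covers $\tX_n$ contain $x_0$ and exhaust $\tX$. Objects attached to $X_n$ carry the index $n$, and forms on $X_n$ are extended by zero.

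The subspaces of $\Gamma(X)$ consisting of the forms which are closed on $X_n$, respectively exact on $X_n$, decrease to $\Gamma_c$, respectively $\Gamma_e$. The difference of their projections is $\Pi_n$, so $\Pi_n\to\Pi$ strongly. It follows that $q_n\to q$. Restricting forms shows that $q_n\ge q_{n+1}$ on $H_1(X_n;\R)$.

The restriction of a class $v\in V$ to $V_n=H^1(X_n;\C)$ is $\Pi_nv$. By the mean value property, for each $x\in\tX$ there is a compactly supported complex form $\alpha_x$ with $A(x)=\Pi\alpha_x$ and $A_n(x)=\Pi_n\alpha_x$ for large $n$. Therefore
\begin{equation}\label{eq:An}
\|A_n(x)-\Pi_nA(x)\|\longrightarrow0.
\end{equation}

Since $H_1(X;\Z)$ is free abelian, we can fix a function $\varepsilon\colon H_1(X;\Z)\to\{\pm1\}$ with $\varepsilon(c+d)=(-1)^{\ai(c,d)}\varepsilon(c)\varepsilon(d)$. Set
\[
\theta_n(v)=\sum_{c\in H_1(X_n;\Z)}\varepsilon(c)\,e^{-\pi q_n(c)/2+2\pi i v(c)},\qquad v\in V_n.
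\]

\begin{defin}
A triple $(\tau,A,E)$ \emph{satisfies Fay's identity} if, for every $v$, the kernel $G(x,x')=E(x,x')\,\tau(v+A(x)+A(x'))$ satisfies
\begin{equation}\label{eq:fay}
G(x_1,x_2)G(x_3,x_4)-G(x_1,x_3)G(x_2,x_4)+G(x_1,x_4)G(x_2,x_3)=0.
\end{equation}
\end{defin}

Given a bidifferential $K=k(x,x')\,dx\,dx'$ with a double pole on the diagonal, and smooth $(0,1)$-forms $\alpha,\beta$ with compact support, we write
\[
K[\alpha,\beta]=\mathrm{p.v.}\iint k(x,x')\,(dx\wedge\alpha(x))\,(dx'\wedge\beta(x')).
\]
The next statement is deduced from classical results in Appendix~\ref{sec:double}.

\begin{prop}\label{prop:prime}
There are antisymmetric holomorphic functions $E_n$ on $\tX_n\times\tX_n$, converging locally uniformly to a function $E$ on $\tX\times\tX$, with the following properties.
\begin{enumerate}[(1)]
\item The triple $(\theta_n,A_n,E_n)$ satisfies Fay's identity.
\item $E(x,x')=0$ exactly when $x$ and $x'$ have the same image in $X$, and $E(x,x')/(x-x')$ equals $1$ on the diagonal.
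\item If $\gamma$ has homology class $c$, then $E(\gamma x,x')=\kappa_\gamma(x)\,e^{2\pi i(A(x'),u_c)}E(x,x')$ for a nowhere vanishing holomorphic function $\kappa_\gamma$.
\item Let $\Pi^e_X$ be the projection onto $\Gamma_e(X)$, and let
\[
K_X=d_xd_{x'}\log E(x,x')-4\pi\,(dA(x),dA(x')).
\]
Then $4\pi(\Pi^e_X\alpha,\beta)=K_X[\alpha,\beta]$ for all smooth $(0,1)$-forms $\alpha,\beta$ on $X$ with compact support.
\end{enumerate}
\end{prop}

\section{The theta function of an arbitrary surface}\label{sec:theta}

The functions $\theta_n$ need not converge, and they depend on the exhaustion. In this section we show that their ratios, taken at suitable random points, converge to an object which depends only on $q$, $\ai$ and $\varepsilon$.

\subsection{A family of measures}
Write $\Lambda=H_1(X;\Z)$, and let $T$ be the compact group $\Hom(\Lambda,\R/\Z)$.

\begin{lemma}\label{lem:measure}
For each $v\in V$ there is a complex measure $\mu_v$ on $T$ with
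\[
\int_Te^{-2\pi iz(c)}\,d\mu_v(z)=\varepsilon(c)\,e^{-\pi q(c)/2+2\pi iv(c)}\qquad(c\in\Lambda).
\]
Its total variation is at most $\exp(2\pi\|\im v\|^2)$, and it depends holomorphically on $v$. The measure $\mu=\mu_0$ is a probability measure.
\end{lemma}

\begin{proof}
Consider the Hilbert space of square-integrable holomorphic forms, with Hermitian product $\langle a,b\rangle=(a,\bar b)$. Its symmetric Fock space is generated by vectors $\mathbf e(a)$ with $\langle\mathbf e(a),\mathbf e(b)\rangle=e^{\langle a,b\rangle}$. The Weyl operators
\[
W(b)\,\mathbf e(a)=e^{-\|b\|^2/2-\langle a,b\rangle}\,\mathbf e(a+b)
\]
are unitary and satisfy $W(b)W(b')=e^{i\im\langle b,b'\rangle}W(b+b')$; see \cite[\S\S19--20]{Par92}.

For $u\in\HH$ put $a(u)=\sqrt{\pi/2}\,(u+i*u)$. Then $\langle a(u),a(u')\rangle=\pi(u,u')+i\pi(Ju,u')$. In particular $\im\langle a(u_c),a(u_d)\rangle=\pi\ai(c,d)$, so $U(c)=\varepsilon(c)W(a(u_c))$ is a unitary representation of $\Lambda$. For $u\in\HH$ we compute
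\[
e^{\pi\|u\|^2}\big\langle U(c)\,\mathbf e(a(u)),\mathbf e(-a(u))\big\rangle=\varepsilon(c)\,e^{-\pi q(c)/2-2\pi u(c)}.
\]
By the spectral theorem, these are the Fourier coefficients of a measure $\mu_{iu}$ of total variation at most $e^{\pi\|u\|^2}\|\mathbf e(a(u))\|^2=e^{2\pi\|u\|^2}$. It is a probability measure if $u=0$. Adding a real vector to $v$ translates $\mu_v$. Finally, a locally bounded family of measures with holomorphic Fourier coefficients is holomorphic.
\end{proof}

\begin{defin}
For $v\in V$, let $\tau(v)\in L^1(\mu)$ be the density of the absolutely continuous part of $\mu_v$ with respect to $\mu$.
\end{defin}

The map $\tau\colon V\to L^1(\mu)$ is holomorphic, $\|\tau(v)\|_1\le e^{2\pi\|v\|^2}$, and $\tau(0)=1$. Comparing Fourier coefficients gives, for almost every $z\in T$,
\begin{equation}\label{eq:periods}
\tau(v+w_c)=\tau(v),\qquad
\tau(v+\lambda_c)=\varepsilon(c)\,e^{\pi q(c)/2-2\pi iz(c)}\,e^{-2\pi iv(c)}\,\tau(v).
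\end{equation}

\begin{prop}\label{prop:fay}
For every $v\in V$ and $x_1,\dots,x_4\in\tX$, the triple $(\tau,A,E)$ satisfies \eqref{eq:fay} $\mu$-almost everywhere.
\end{prop}

\begin{proof}
The proof of Lemma~\ref{lem:measure} also applies to $X_n$. There it gives the measures $\theta_n(z+v)\,dz$ on the torus $T_n=H^1(X_n;\R/\Z)$. In particular the analytic function $\theta_n$ is positive almost everywhere on $T_n$. We will recover these measures from the $\mu_v$ by adding Gaussian noise.

Since $q_n\ge q_{n+1}$, there are independent centered Gaussian vectors $\xi_n\in H^1(X_n;\R)$ such that $\xi_n(c)$ has variance $(q_n(c)-q_{n+1}(c))/4\pi$. Let $(\Xi,\nu)$ be the probability space of sequences $(\xi_n)$. After removing a null set, $\sum_{k\ge n}\xi_k(c)$ converges everywhere on $\Xi$, for all $n$ and all $c\in H_1(X_n;\Z)$. Define $z_n\colon T\times\Xi\to T_n$ by
\[
z_n(c)=z(c)+\sum_{k\ge n}\xi_k(c).
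\]
As $q_k\to q$, the noise multiplies the Fourier coefficient at $c$ by $e^{-\pi(q_n(c)-q(c))/2}$. So $z_n$ pushes $\mu_v\otimes\nu$ forward to $\theta_n(z+\Pi_nv)\,dz$.

Let $\mathcal F_n$ be the $\sigma$-algebra generated by $z_n,\xi_1,\dots,\xi_{n-1}$. These $\sigma$-algebras increase. Together they generate the Borel sets, because $z(c)=\lim z_n(c)$. Put
\[
\tau_n(v')=\theta_n(z_n+v')/\theta_n(z_n),\qquad v'\in V_n.
\]
Since $z_n$ does not involve $\xi_1,\dots,\xi_{n-1}$, the density of $\mu_v\otimes\nu$ with respect to $\mu\otimes\nu$ on $\mathcal F_n$ is $\tau_n(\Pi_nv)$. Densities along a generating filtration converge almost surely to the density of the absolutely continuous part \cite[Section 4.3]{Dur19}. Hence $\tau_n(\Pi_nv)\to\tau(v)$ almost surely.

By Lemma~\ref{lem:measure} for $X_n$ and Cauchy's estimate, the maps $\tau_n\colon V_n\to L^1(\mu\otimes\nu)$ are Lipschitz on balls, uniformly in $n$. Together with \eqref{eq:An}, this gives
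\[
\tau_n\big(\Pi_nv+A_n(x)+A_n(x')\big)\longrightarrow\tau\big(v+A(x)+A(x')\big)
\]
in probability. Now divide Fay's identity for $\theta_n$ at the point $z_n+\Pi_nv$ by $\theta_n(z_n)^2$, and let $n\to\infty$.
\end{proof}

\subsection{Thin subspaces}
We want to fix $z$ and treat $\tau$ as an ordinary function of $v$. This is possible on small enough subspaces of $V$.

\begin{defin}
Let $(b_k)$ be a sequence of non-zero vectors in $V$ with $\sum\|b_k\|^{1/2}<\infty$. The \emph{thin subspace} with \emph{generators} $b_k$ is the image of the map $\ell^1\to V$, $t\mapsto\sum t_kb_k$, equipped with the quotient norm.
\end{defin}

A thin subspace is a separable Banach space in which the generators span a dense subspace. We will use three closure properties, in which all inclusions are continuous.
\begin{enumerate}[(a)]
\item Countably many thin subspaces lie in a single one. To see this, rescale their generators.
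\item A holomorphic map $\sum a_kx^k$ from the unit disk to $V$ is a holomorphic map to some thin subspace. Use the generators $r^ka_k$ on $\{|x|<r\}$, and apply (a) to a sequence $r\to1$.
\item A thin subspace contained in the closure of a linear subspace $D\subset V$ lies in a thin subspace with generators in $D$. Indeed, we can write $b_k=\sum_j2^{-j}b_{kj}$ with $b_{kj}\in D$ and $\|b_{kj}\|\le2^{3-j}\|b_k\|$.
\end{enumerate}

\begin{lemma}\label{lem:entire}
Let $\BB$ be a thin subspace. For almost every $z\in T$ there is an entire function $\tau_z$ on $\BB$, such that for each $v\in\BB$ we have $\tau_z(v)=\tau(v)(z)$ almost everywhere.
\end{lemma}

\begin{proof}
Expand $\tau(\sum t_kb_k)=\sum_mc_mt^m$, where $m$ ranges over finitely supported multi-indices and $c_m\in L^1(\mu)$. The polydisk $|t_k|\le r\|b_k\|^{-1/2}$ has bounded image in $V$. So Cauchy's estimate gives $\|c_m\|_1\le M_r\prod_k(\|b_k\|^{1/2}/r)^{m_k}$ for some constant $M_r$. Given $R$, for large $r$ we get
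\[
\sum_m\|c_m\|_1R^{|m|}\le M_r\prod_k\big(1-R\|b_k\|^{1/2}/r\big)^{-1}<\infty.
\]
Hence $\sum c_m(z)t^m$ is entire on $\ell^1$ for almost every $z$. It is almost surely invariant under the kernel of $\ell^1\to\BB$, since this can be tested on countable dense sets.
\end{proof}

\section{Two surfaces with the same theta function}\label{sec:two}

Let $X$, $Y$ and $\phi$ be as in Theorem~\ref{mainthm}. We use $\phi$ to identify $H_1(X;\Z)$ with $\Lambda=H_1(Y;\Z)$, and we take the same $\varepsilon$ for both surfaces. They then share $\HH$, $J$, the vectors $\lambda_c$ and the map $\tau$. We write $A,E$ for the Abel map and prime form of $X$, and $A',E'$ for those of $Y$.

By Lemma~\ref{lem:span} and (a)--(c), there is a thin subspace $\BB$ with generators in the span of the $\lambda_c$, such that $A$ and $A'$ are holomorphic maps to $\BB$. If $V_0=V$, we choose it more carefully. We first take a thin subspace $\BB_0$ with generators in the span of the $u_c$, which contains all $u_c$ and $w_c$ and to which $A$ and $A'$ map holomorphically. Then we take $\BB\supset\BB_0$.

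Apply Lemma~\ref{lem:entire}, and test \eqref{eq:periods} and Proposition~\ref{prop:fay} on countable dense sets. For almost every $z$ we get an entire function on $\BB$ with the following properties. We fix one, and from now on call it $\tau$.
\begin{itemize}
\item $\tau(0)=1$, and both $(\tau,A,E)$ and $(\tau,A',E')$ satisfy Fay's identity.
\item $\tau(v+\lambda_c)=\kappa_ce^{\ell_c(v)}\tau(v)$, where $\kappa_c\neq0$ and $\ell_c(v)=-2\pi i(v,u_c)$.
\item If $V_0=V$, then $\tau(v+w_c)=\tau(v)$.
\end{itemize}
Replacing $\phi$ by $-\phi$ replaces $A$ by $-A$. This preserves the list, because Fay's identity for $-A$ at $v+\sum A(x_i)$ is Fay's identity for $A$ at $v$.

\begin{defin}
A vector $\delta\in\BB$ is a \emph{quasi-period} if $\tau(v+\delta)=\kappa e^{\ell_\delta(v)}\tau(v)$ for some $\kappa\ne0$ and $\ell_\delta\in\BB^*$.
\end{defin}

The aim of this section is the following.

\begin{prop}\label{prop:graph}
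After replacing $\phi$ by $-\phi$ if necessary, there is a biholomorphism $\psi$ from an open subset of $X$ to an open subset of $Y$, whose graph $C$ is closed in $X\times Y$ and has these properties:
\begin{enumerate}[(1)]
\item $\int_C\sigma_c^X\wedge\sigma_d^Y=\ai(c,d)$ for all $c,d\in\Lambda$. In particular $C\ne\emptyset$.
\item Any two values of $A(x)-A'(y)$ on the preimage $\widetilde C\subset\tX\times\tY$ of $C$ differ by a quasi-period.
\end{enumerate}
\end{prop}

In sums of vectors we abbreviate $A(x)$ to $x$ and $A'(y)$ to $y$. The word \emph{generic} means outside a meager set of parameters. The linear algebra below is governed by minors which are holomorphic in the parameters. So a linear dependence which holds on a non-meager set holds identically, one which fails somewhere fails generically, and unique solutions of linear systems are meromorphic in the parameters.

We will often use that the derivatives $\dot A(x)$, for $x$ in any non-empty open set, span a dense subspace of $\BB$. Indeed, a functional killing them kills every $\lambda_c$. The same holds for $A'$.

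\subsection{Quasi-periods}
Quasi-periods are exactly the periods of the Hessian $\Hess\log\tau$. They form a closed subgroup of $\BB$, on which $\ell_\delta$ depends continuously. Computing $\tau(v+\delta+\delta')$ in two ways gives
\begin{equation}\label{eq:comm}
\ell_\delta(\delta')-\ell_{\delta'}(\delta)\in2\pi i\Z.
\end{equation}

\begin{lemma}\label{lem:qp}
The following hold, and likewise with $Y$ in place of $X$.
\begin{enumerate}[(1)]
\item $\Hess\log\tau$ is not constant.
\item If $\tau(v+\delta+x)/\tau(v+x)$ is the product of a function of $v$ and a function of $x\in\tX$, then $\delta$ is a quasi-period.
\item If $A(x_1)-A(x_2)$ is a quasi-period, then $x_1$ and $x_2$ have the same image in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the Hessian were a constant form $H$, then $\ell_c(\lambda_d)=H(\lambda_c,\lambda_d)$ would be symmetric in $c$ and $d$. But $\ell_c(\lambda_d)-\ell_d(\lambda_c)=2\pi i\,\ai(c,d)$.

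(2) Let $R(v)=\tau(v+\delta)/\tau(v)$. The hypothesis gives $\Hess\log R\,(\dot A(x),\cdot)=0$ for all $x$. By density, $\Hess\log R=0$.

(3) Suppose that $E(x_1,x_2)\ne0$. In \eqref{eq:fay}, use the quasi-period to replace $x_1$ by $x_2$ in each argument of $\tau$. All three terms acquire the same exponential factor in $v$, and we obtain
\[
\tau(v+2x_2)\,\tau(v+x_3+x_4)=k(x_3,x_4)\,\tau(v+x_2+x_3)\,\tau(v+x_2+x_4)
\]
with $k$ independent of $v$. By (2), $A(x_3)-A(x_2)$ is a quasi-period for every $x_3$. So the derivative of $\Hess\log\tau$ along each $\dot A(x_3)$ vanishes, contradicting (1).
\end{proof}

\subsection{Pencils on $Y$}
For $v\in\BB$ let $G_v(y,y')=E'(y,y')\,\tau(v+y+y')$. Suppose that $G_v\not\equiv0$, as is the case generically. Fay's identity for $Y$ then says that
\[
G_v(y,y')=a(y)b(y')-b(y)a(y'),
\]
where $a,b$ is a basis of the two-dimensional space $P_v$ spanned by the functions $G_v(\cdot,y')$. We call $P_v$ a \emph{pencil}. The Wronskian of $a$ and $b$ at $y$ is $\pm\tau(v+2y)$.

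Let $\gamma$ be a deck transformation of $\tY$ with homology class $d$. By Proposition~\ref{prop:prime}(3), there is a function $j_\gamma$ independent of $v$ such that
\begin{equation}\label{eq:auto}
a(\gamma y)=j_\gamma(y)\,e^{\ell_d(v)}a(y)\quad\text{for all }a\in P_v;
\qquad\text{also}\qquad P_{v+\lambda_c}=e^{\ell_c\circ A'}P_v.
\end{equation}
So $f_v=a/b$ is a non-constant meromorphic function on $Y$, defined up to a M\"obius transformation. The next lemma is where infinite genus is essential.

\begin{lemma}\label{lem:indep}
For generic $(v,x,x')\in\BB\times\tX\times\tX$, the functions $f_{v+x}$ and $f_{v+x'}$ are algebraically independent.
\end{lemma}

\begin{proof}
We first claim that for generic $v$, the functions $y\mapsto\tau(v+x+y)$, with $x\in\tX$, have no common zero. Otherwise there is a closed disk $D\subset\tY$ such that the closed set of those $v$ having a common zero in $D$ has non-empty interior. Fix $x_1$. For $v$ in a smaller open set, the zeros of $y\mapsto\tau(v+x_1+y)$ near $D$ are given by finitely many holomorphic functions of $v$ with disjoint graphs. One of them, say $\eta$, satisfies $\tau(v+x+\eta(v))=0$ for all $x$ and all $v$ in a non-empty open set. For $x$ near $x_1$, this forces $\eta(v+x-x_1)=\eta(v)$. So $d\eta$ kills $\dot A(x)$ for all $x$ near $x_1$, and $\eta$ is locally constant. Then $\tau$ vanishes on an open set, a contradiction.

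Fix a countable dense set $S\subset\tY$. Choose $(v,x)$ so that for all $y_0\in S$ the claim holds at $v+y_0$ and $\tau(v+x+2y_0)\ne0$. There are only countably many pairs $(y_0,y)\in S\times\tY$ with $\tau(v+x+y_0+y)=0$. By the claim, a generic $x'$ has $\tau(v+x'+y_0+y)\neq0$ for all of them. Thus, for $y_0\in S$, the functions $G_{v+x}(\cdot,y_0)$ and $G_{v+x'}(\cdot,y_0)$ vanish together only where $E'(\cdot,y_0)$ does. So the image of $y_0$ in $Y$ is alone in its fiber under $(f_{v+x},f_{v+x'})$.

If the two functions were algebraically dependent, this map would factor through a non-constant holomorphic map from $Y$ to a closed Riemann surface. An open map for which a dense set of points are alone in their fibers is injective. This is impossible, as $Y$ has infinite genus. So the functions are independent for one choice of parameters. Applying the remark on minors in each degree, they are independent generically.
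\end{proof}

\subsection{Relations among pencils}
Let $P,P',P''$ be pencils whose functions $f,f',f''$ are pairwise algebraically independent. The span $PP'\cong P\otimes P'$ of the products is the space of forms of bidegree $(1,1)$ on the surface $\PP^1\times\PP^1$ with function field $\C(f,f')$. A point of this surface is a pair of lines $\C a\subset P$, $\C a'\subset P'$, and the forms vanishing there make up $aP'+Pa'$. The point is determined by its \emph{ratio} $a/a'$, a function on $\tY$ defined up to a constant factor.

We call the three pencils \emph{related} if multiplication is not injective on $P\otimes P'\otimes P''$. Equivalently, $f''=F_0/F_1$ with $F_0,F_1\in PP'$. By independence, $F_0$ and $F_1$ have no common factor, and the plane $\langle F_0,F_1\rangle$ is unique. We say that this plane \emph{represents} $P''$. It has one or two base points on $\PP^1\times\PP^1$, and we write $\Bs(P,P';P'')$ for the set of their ratios.

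Given $v$ and $x_1,\dots,x_4\in\tX$, set $P_{ij}=P_{v+x_i+x_j}$. We now use Fay's identity for $X$.

\begin{lemma}\label{lem:six}
After replacing $\phi$ by $-\phi$ if necessary, the following holds for a non-meager set of $(v,x_1,\dots,x_4)$: the triples $P_{12},P_{13},P_{14}$ and $P_{12},P_{23},P_{24}$ are both related, and
\begin{equation}\label{eq:bs}
\Bs(P_{13},P_{14};P_{12})=\Bs(P_{23},P_{24};P_{12}).
\end{equation}
\end{lemma}

\begin{proof}
Passing from $(A,v)$ to $(-A,v+\sum A(x_i))$ exchanges each $P_{ij}$ with the \emph{opposite} pencil $P_{kl}$, where $\{i,j,k,l\}=\{1,2,3,4\}$. So it suffices to show that for generic parameters the conclusion holds either as stated or after this exchange.

Generically all $E(x_i,x_j)$ are non-zero, and two pencils sharing an index have independent functions. The spaces
\[
W_1=P_{12}P_{34},\qquad W_2=P_{13}P_{24},\qquad W_3=P_{14}P_{23}
\]
are generically four-dimensional. For $W_1$ this follows by specializing to $x_3=x_1$, and the other two are similar.

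Take Fay's identity for $X$ at $v+y+y'$ and multiply it by $E'(y,y')^2$. Its three terms are non-degenerate symmetric tensors $\Phi_k\in W_k\otimes W_k$, each the product of two symplectic ones. The inverse of $\Phi_k$ is a quadratic form $Q_k$ on $W_k$. It is a multiple of the determinant, so its null vectors are the decomposable tensors.

Give $W=W_1\oplus W_2\oplus W_3$ the form $Q_1\oplus Q_2\oplus Q_3$, and let $N$ be the kernel of the sum map from $W$ to functions on $\tY$. The identity $\Phi_1+\Phi_2+\Phi_3=0$ on $\tY\times\tY$ says that $N^\perp$ is totally isotropic. So $N$ contains a subspace $L=L^\perp$ of dimension six. As $L\cap W_k=0$, the projection $L\to W_k$ is onto, and its kernel has dimension two. The three kernels give planes of functions
\[
R\subset W_1\cap W_2,\qquad R'\subset W_1\cap W_3,\qquad R''\subset W_2\cap W_3.
\]
Since $L$ is isotropic, the two quadratic forms defined on each plane are opposite, and the two planes in each $W_k$ are orthogonal complements. Thus the three planes have the same radical, and so the same rank.

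\smallskip
\textbf{Rank zero.} A totally isotropic plane in $W_k$ is a multiple of one of its two pencils. So $R$ is a multiple of $P_{12}$ or $P_{34}$, and also a multiple of $P_{13}$ or $P_{24}$. This contradicts independence.

\smallskip
\textbf{Rank two.} A non-degenerate plane in $PP'$ has the form $aa'\langle1,ff'\rangle$, for suitable bases $a,af$ of $P$ and $a',a'f'$ of $P'$. Its orthogonal complement is $aa'\langle f,f'\rangle$. In both planes, the displayed generators span the two null lines. Write $\doteq$ for equality up to a constant factor. Matching the null lines of $R$ and of $R'$, we get bases $a_{ij},a_{ij}f_{ij}$ of $P_{ij}$ with
\[
f_{12}f_{34}\doteq f_{13}f_{24},\qquad f_{12}/f_{34}\doteq f_{14}f_{23},
\]
\[
R''=a_{13}a_{24}\langle f_{13},f_{24}\rangle=a_{14}a_{23}\langle f_{23},f_{14}\rangle.
\]
The null lines of $R''$ can match in two ways. In the first,
\[
a_{13}a_{24}f_{13}\doteq a_{14}a_{23}f_{23},\qquad a_{13}a_{24}f_{24}\doteq a_{14}a_{23}f_{14}.
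\]
Then $f_{12}\doteq f_{13}f_{14}\doteq f_{23}f_{24}$, so both triples are related. Both sides of \eqref{eq:bs} consist of
\[
\frac{a_{13}f_{13}}{a_{14}}\doteq\frac{a_{23}f_{23}}{a_{24}}
\qquad\text{and}\qquad
\frac{a_{13}}{a_{14}f_{14}}\doteq\frac{a_{23}}{a_{24}f_{24}}.
\]
In the second way,
\[
\frac{a_{24}}{a_{23}}\doteq\frac{a_{14}f_{14}}{a_{13}f_{13}}
\qquad\text{and}\qquad
\frac{a_{24}f_{24}}{a_{23}f_{23}}\doteq\frac{a_{14}}{a_{13}}.
\]
Then $f_{34}\doteq f_{24}/f_{23}\doteq f_{13}/f_{14}$, and we get the conclusion for the opposite pencils.

\smallskip
\textbf{Rank one.} The common radical is spanned by a function $g=a_{12}a_{34}=a_{13}a_{24}=a_{14}a_{23}$ with $a_{ij}\in P_{ij}$. A plane in $PP'$ with radical $\C aa'$ has the form $aa'\langle1,f+f'\rangle$, for suitable bases $a,af$ and $a',a'f'$. Its orthogonal complement is $aa'\langle1,f-f'\rangle$. Write $\equiv$ for equality up to an additive constant. We can scale bases $a_{ij},a_{ij}f_{ij}$ so that the three planes give
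\[
f_{12}+f_{34}\equiv f_{13}+f_{24},\quad f_{12}-f_{34}\equiv f_{14}+f_{23},\quad f_{13}-f_{24}\equiv t\,(f_{23}-f_{14})
\]
for some $t\neq0$. Each $Q_k$ takes opposite values on $g(f+f')$ and $g(f-f')$. So if $s=Q_1(g(f_{12}+f_{34}))$, then $s\neq0$, $Q_2(g(f_{13}-f_{24}))=s$ and $Q_3(g(f_{23}-f_{14}))=-s$. Since $Q_2=-Q_3$ on $R''$, we get $t^2=1$.

If $t=1$, then $f_{12}\equiv f_{13}+f_{14}\equiv f_{23}+f_{24}$, and both sides of \eqref{eq:bs} consist of the single ratio $a_{13}/a_{14}=a_{23}/a_{24}$. If $t=-1$, then $f_{34}\equiv f_{24}-f_{23}\equiv f_{13}-f_{14}$, and we get the conclusion for the opposite pencils.
\end{proof}

We fix the sign of $\phi$ accordingly. The function in the next lemma plays the role of a prime form with one argument on each surface.

\begin{lemma}\label{lem:mixed}
There is a non-zero meromorphic function $m$ on $\tX\times\tY$ such that, for generic $(v,x_1,x_2,x_3)$, the three planes $m(x_i,\cdot)P_{v+x_i}$ are distinct and span a space of dimension three. Moreover, there are points $x_*,y_*$ such that
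\begin{equation}\label{eq:mult}
m(\gamma x,y)=e^{-\ell_c(y-y_*)}m(x,y),\qquad m(x,\gamma'y)=e^{-\ell_d(x-x_*)}m(x,y)
\end{equation}
for all deck transformations $\gamma,\gamma'$, with homology classes $c,d$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:six}, the pencils $P_{v+x},P_{v+x'},P_{v+x''}$ are related for a non-meager set of parameters, and hence generically.

\smallskip
\textbf{Step 1: a common base point.} Take generic $v$ and $x,x',s,t\in\tX$. Consider the planes in $P_{v+x}P_{v+x'}$ which represent $P_{v+s}$ and $P_{v+t}$. They define the rational self-map $(f_{v+s},f_{v+t})$ of $\PP^1\times\PP^1$. This map is birational: any three of the four pencils are related, so $f_{v+x}$ and $f_{v+x'}$ lie in $\C(f_{v+s},f_{v+t})$. Two curves of bidegree $(1,1)$ have intersection number two. So if the planes had no common base point, the map would have degree two. Hence they have one. It is unique, because the planes are distinct and so span the hyperplane of forms vanishing there.

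This point is meromorphic in the parameters. As a function of $t$ it takes values among the at most two base points of the first plane, so it is independent of $t$. Similarly it is independent of $s$. Let $\rho(v,x,x')$ be its ratio, normalized to take the value $1$ at a fixed generic point $y_*$. Up to a constant, it is the only function lying in $\Bs(P_{v+x},P_{v+x'};P_{v+s})$ for all generic $s$.

\smallskip
\textbf{Step 2: $\rho$ does not depend on $v$.} The function $\rho(v+x_1,x_3,x_4)$ lies in the left side of \eqref{eq:bs}. Put $v'=v+x_2$. For a non-meager set of parameters, Lemma~\ref{lem:six} gives
\[
\rho(v'+x_1-x_2,x_3,x_4)\in\Bs(P_{v'+x_3},P_{v'+x_4};P_{v'+x_1}).
\]
There is an open dense set of parameters on which $\rho$ and the representing plane vary holomorphically, and this plane has at most two base points. On this set the condition is closed, so it holds on a non-empty open set. Its right side does not involve $x_2$. So the left side is independent of $x_2$, first locally and then identically. Thus the derivative of $\rho$ in its first argument vanishes along every $\dot A(x_2)$. By density, $\rho=\rho(x,x')$ is independent of $v$.

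\smallskip
\textbf{Step 3: the function $m$.} Fix generic $v,s,t$. Let $N\subset P_{v+s}P_{v+t}$ be the three-dimensional space of forms vanishing at the point with ratio $\rho(s,t)$. For generic $x$, the plane representing $P_{v+x}$ lies in $N$. It equals $m_xP_{v+x}$ for some meromorphic function $m_x$ on $\tY$.

For generic $x,x'$, these two planes are distinct, so they span $N$ and meet in a line. Let $h=m_xa=m_{x'}a'$ span this line, with $a\in P_{v+x}$ and $a'\in P_{v+x'}$. Then
\[
\frac{h}{m_xm_{x'}}\,N=aP_{v+x'}+P_{v+x}a'.
\]
The left side contains a multiple of $P_{v+x''}$ for every generic $x''$. By Step 1, $\rho(x,x')\doteq a/a'=m_{x'}/m_x$.

Fix a generic $x_*$ and set $m(x,\cdot)=\rho(x_*,x)$. This function does not depend on $v$, and the planes $m(x,\cdot)P_{v+x}$ all lie in $N/m_{x_*}$. Finally, $m(x,\cdot)$ is the normalized quotient of an element of $P_{v+x_*}$ by an element of $P_{v+x}$, and multiplying a pencil by a function does not move base points. So \eqref{eq:mult} follows from \eqref{eq:auto}.
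\end{proof}

\subsection{The divisor of $m$}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
By \eqref{eq:mult}, the divisor of $m$ descends to $X\times Y$. Let $C$ be the divisor left after removing the components which are fibers of the two projections.

Fibers do not contribute to the integral of $\sigma^X_c\wedge\sigma^Y_d$. So the integral over $C$ is, up to a universal sign, the Chern number on the torus $c\times d$ of the line bundle with multipliers \eqref{eq:mult}. This number depends only on $\ell_c(\lambda_d)-\ell_d(\lambda_c)$. By Proposition~\ref{prop:prime}(3), for generic $x_1,x_2$ the function $E(x,x')/(E(x_1,x')E(x,x_2))$ on $\tX\times\tX$ has multipliers of the same form. Its divisor is the diagonal, up to fibers. Hence
\[
\int_C\sigma_c^X\wedge\sigma_d^Y=\int_X\sigma_c\wedge\sigma_d=\ai(c,d).
\]

Next we show that every component of $C$ has multiplicity $k=1$. Let $(x,y)$ be a generic point of a lift of the component. Choose generic $x',x''$, so that $m(x',\cdot)$ and $m(x'',\cdot)$ are finite and non-zero at $y$, and then choose a generic $v$. By Lemma~\ref{lem:mixed}, the functions in $m(x,\cdot)P_{v+x}$ have no pole at $y$. If $k<0$, all of $P_{v+x}$ therefore vanishes at $y$. Then its Wronskian $\tau(v+x+2y)$ vanishes, which is false for generic $v$. The lemma also gives non-zero $a\in P_{v+x}$ and $a'\in P_{v+x'}$ with
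\begin{equation}\label{eq:meet}
m(x,\cdot)\,a=m(x',\cdot)\,a'.
\end{equation}
If $k\ge2$, then $a'$ has a multiple zero at $y$. So $\tau(v+x'+2y)=0$, which is again false.

Now let $(x,y)$ and $(x',y')$ be a generic pair of points of $\widetilde C$, on any two components, and let $v$ be generic. In \eqref{eq:meet} we must have $a'(y)=0$ and $a(y')=0$. So $a\doteq G_{v+x}(\cdot,y')$ and $a'\doteq G_{v+x'}(\cdot,y)$. Since $m$ does not depend on $v$, it follows that
\[
\frac{\tau(v+x+y'+y'')}{\tau(v+x'+y+y'')}
\]
is the product of a function of $v$ and a function of $y''\in\tY$. By Lemma~\ref{lem:qp}(2), the vector $(A(x)-A'(y))-(A(x')-A'(y'))$ is a quasi-period. As quasi-periods form a closed set, this holds for all pairs of points of $\widetilde C$.

By Lemma~\ref{lem:qp}(3), both projections are injective on $C$. They are non-constant on each component, hence open on the normalization of $C$. So they are open embeddings, and $C$ is the graph of a biholomorphism between open sets.
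\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We keep the notation of Section~\ref{sec:two}. Let $Z$ be the space obtained by gluing $X$ to $Y$ along $\psi$. It is Hausdorff because $C$ is closed, and connected because $C\ne\emptyset$. So it is a Riemann surface. Put $O=X\cap Y\subset Z$. It remains to prove the following.

\begin{prop}\label{prop:small}
The sets $Z\ssm X$ and $Z\ssm Y$ have measure zero and are totally disconnected.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{mainthm} and~\ref{monster}]
By Proposition~\ref{prop:graph}(1), the class $c-\phi(c)$ has zero intersection in $Z$ with every class coming from $Y$. A closed totally disconnected subset of a surface does not separate it locally, so $H_1(Y;\Z)\to H_1(Z;\Z)$ is onto. This proves i).

A point of $Z\ssm X$ has arbitrarily small neighborhoods with boundary in $X$, so it gives a planar end of $X$. The same holds for $Y$. If there are no planar ends, then $X=Z=Y$, which proves ii).

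The Loch Ness monster has no planar end and no non-zero isotropic class. This gives one direction of Theorem~\ref{monster}, and the other is clear.
\end{proof}

The proof of Proposition~\ref{prop:small} uses one more lemma, which also holds with $X$ and $Y$ exchanged.

\begin{lemma}\label{lem:transfer}
Let $\alpha\in\Gamma_{c0}(X)$, extended by zero to $Z$.
\begin{enumerate}[(1)]
\item The form $\alpha|_Y$ is closed, and it has the same periods $\Lambda\to\R$ as $\alpha$.
\item If $\alpha=dg$ on a disk $\Delta\subset Y$, with $g$ continuous, then $g$ is constant on every continuum in $\Delta\ssm X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\alpha$ as a limit of smooth closed forms $\alpha_k$ with compact support in $X$. Each $\alpha_k$ is smooth and closed on $Z$. It is a real combination of forms $\sigma_c^X$, plus the differential of a function with compact support in $X$. So (1) holds for $\alpha_k$ by Proposition~\ref{prop:graph}(1), and it passes to the limit.

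On $\Delta$ write $\alpha_k=dg_k$, with constants chosen so that $g_k\to g$ in $W^{1,2}_{\mathrm{loc}}$. Each $g_k$ is constant on the given continuum. A subsequence converges to $g$ outside a set of capacity zero \cite[Chapter 4]{HKM93}. In a continuum with more than one point, every non-empty relatively open subset has positive capacity. So $g$ is constant on a dense subset of the continuum, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
The arguments are symmetric in $X$ and $Y$, so we consider $F=Z\ssm X=Y\ssm O$. Since $F$ is locally compact, it is totally disconnected once every small continuum in it is a point. For $u\in\HH$, let $u^X$ and $u^Y$ be the corresponding harmonic forms on the two surfaces.

\smallskip
\textbf{Case 1: $V_0\ne V$.} By Lemma~\ref{lem:span}, there is $u\ne0$ with $\|Ju\|=\|u\|$. Then $*u^X=(Ju)^X$ and $*u^Y=(Ju)^Y$. By \eqref{eq:decomp}, both $u^X$ and $*u^X$ lie in $\Gamma_{c0}(X)$.

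By Lemma~\ref{lem:transfer}(1), the form $1_O*u^X$ is closed on $Y$ and has the periods of $Ju$. Its norm is at most $\|u\|=\|Ju\|$. By minimality it equals $*u^Y$. So the non-zero harmonic form $u^Y$ vanishes almost everywhere on $F$, and $F$ has measure zero. Also $u^X=u^Y$ on $O$.

By Lemma~\ref{lem:transfer}(2), a local primitive of $u^Y+i*u^Y$ is constant on each small continuum in $F$. This primitive is a non-constant holomorphic function, so the continuum is a point.

\smallskip
\textbf{Case 2: $V_0=V$.} Here we use the periods $w_c$ of $\tau$, and proceed in three steps.

\emph{Step 1: $w_c^X=w_c^Y$ on $O$, and $K_X=K_Y$ on $O\times O$.} In a local coordinate $x$ on $O$, let $a(x)$ and $b(x)$ be branches of the Abel maps of $X$ and of $Y$. By Proposition~\ref{prop:graph}(2), the vector $\delta=(a-b)(x)-(a-b)(x_1)$ is a quasi-period. It vanishes at $x=x_1$, so \eqref{eq:comm} and continuity give
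\[
\ell_\delta(\lambda_c)=\ell_c(\delta)=-2\pi i(\delta,u_c),\qquad\ell_\delta(w_c)=0.
\]
As $\lambda_c=\frac12(w_c+iu_c)$, we get $\ell_\delta(u_c)=-4\pi(\delta,u_c)$. The $u_c$ span a dense subspace of $\BB_0$, so
\begin{equation}\label{eq:ell}
\ell_\delta=-4\pi(\delta,\cdot)\quad\text{on }\BB_0.
\end{equation}
In particular $(\delta,w_c)=0$. By the definition of the Abel maps, this means that $w_c^X=w_c^Y$ on $O$.

Let $H_v$ be the Hessian of $\log\tau$ at $v$. Differentiating \eqref{eq:ell} in $x$ gives
\begin{equation}\label{eq:hess}
H_v(\dot a-\dot b,\cdot)=-4\pi(\dot a-\dot b,\cdot)\quad\text{on }\BB_0.
\end{equation}
An antisymmetric kernel $G$ of rank two with Wronskian $W$ satisfies $\partial_x\partial_{x'}\log G=W(x)W(x')/G^2$. So Fay's identity for $X$ yields
\begin{multline}\label{eq:liouville}
\partial_x\partial_{x'}\log E+H_v(\dot a(x),\dot a(x'))\\
=k(x,x')\,\frac{\tau(v+a(x)-a(x'))\,\tau(v-a(x)+a(x'))}{\tau(v)^2},
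\end{multline}
where $k\neq0$ is independent of $v$. Here $x$ and $x'$ are any two distinct points of $O$, each with its own coordinate and branch. There is a corresponding formula for $Y$, with $E'$ and $b$.

Compare the two formulas as functions of $v$. Their left sides differ by an additive constant, by \eqref{eq:hess}. Their right sides differ by a constant factor, by Proposition~\ref{prop:graph}(2). For a dense set of $(x,x')$, the left side of \eqref{eq:liouville} is not constant, by Lemma~\ref{lem:qp}(1) and analyticity. So the factor is $1$ and the two left sides are equal. By \eqref{eq:hess}, the symmetric form $H_v+4\pi(\cdot,\cdot)$ takes the same value on $(\dot a(x),\dot a(x'))$ as on $(\dot b(x),\dot b(x'))$. Subtracting, we get $K_X=K_Y$.

\emph{Step 2: $F$ has measure zero.} Choose a class $c$ which is not isotropic, and put $w=w_c^Y\ne0$. Apply Lemma~\ref{lem:transfer}(1) to $*w_c^X$. By Step 1, it shows that $1_O*w$ is closed on $Y$ with the periods of $Jw_c$. These are also the periods of $*w$. Hence
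\[
1_F*w=dh
\]
for some $h\in W^{1,2}_{\mathrm{loc}}(Y)$. The function $h$ is locally constant on $O$, so it takes a countable set $S$ of values there. On $h^{-1}(S)$ we have $dh=0$ almost everywhere, while $w\ne0$ almost everywhere. So $h^{-1}(S)=O$ up to a null set.

Let $g$ be a bounded function with $dg\in\Gamma_e(Y)$, and let $\chi\in C_c^\infty(\R)$. Since $w\perp\Gamma_e(Y)$ and $dh\wedge*w=0$ pointwise,
\[
0=\int_Yd\big(g\,\chi(h)\big)\wedge*w=\int_Y\chi(h)\,dg\wedge*w.
\]
So $h$ pushes the finite signed measure $dg\wedge*w$ forward to zero. Evaluating on $\R\ssm S$ gives $\int_Fdg\wedge*w=0$. By truncation, this holds for all $dg\in\Gamma_e(Y)$. Now $w-\sigma_c^Y\in\Gamma_e(Y)$, and therefore
\[
\int_Fw\wedge*w=\int_F\sigma_c^Y\wedge*w=\int_Y\sigma_c^Y\wedge dh=0.
\]
So $F$ has measure zero. By symmetry, so does $Z\ssm Y$.

\emph{Step 3: $F$ is totally disconnected.} We now have $\Gamma(X)=\Gamma(Y)=\Gamma(Z)$. Let $D=\Pi_X^e-\Pi_Y^e$. By Step 1 and Proposition~\ref{prop:prime}(4), $(D\alpha,\beta)=0$ for smooth $(0,1)$-forms with compact support in $O$. By density, this holds for all square-integrable $(0,1)$-forms. So the real operator $D$ preserves the type of a form, which means that it commutes with $*$.

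Let $g\in C_c^\infty(Y)$. The form $dg$ is exact on both surfaces, so $D(dg)=0$, and hence $D(*dg)=0$. Since $\Pi_Y^e(*dg)=0$, we get $\Pi_X^e(*dg)=0$. This says that $dg\in\Gamma_{c0}(X)$. By Lemma~\ref{lem:transfer}(2), every such $g$ is constant on each small continuum in $F$. So these continua are points.
\end{proof}

\appendix
\section{Doubles and the prime form}\label{sec:double}

Here we prove Proposition~\ref{prop:prime}. We use the following facts about a closed Riemann surface with a canonical homology basis $a_j,b_j$, normalized Abel map $A$ and Riemann theta function $\theta$; see \cite[Chapter II]{Fay73} or \cite[Chapter IIIb]{Mum84}.
\begin{itemize}
\item The prime form $E$, written in a coordinate on the universal cover, is antisymmetric and asymptotic to $x-x'$ on the diagonal. It vanishes, simply, exactly at pairs of points with the same image.
\item Up to nowhere vanishing factors depending only on $x$, it is unchanged when $x$ goes around $a_j$, and it is multiplied by $e^{2\pi iA_j(x')}$ when $x$ goes around $b_j$.
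\item In the variable $x$, the bidifferential $d_xd_{x'}\log E$ is the unique differential with vanishing $a$-periods whose only singularity is $dx\,dx'/(x-x')^2$.
\item The triple $(\theta,A,E)$ satisfies \eqref{eq:fay}. This is the trisecant identity.
\end{itemize}

\subsection{The period matrix of the double}
Let $\widehat X_n$ be the double of $X_n$, with its antiholomorphic involution $r$. A form $u\in\HH_n$ satisfies the Neumann boundary condition. So it extends to a harmonic form on $\widehat X_n$ with $r^*u=u$ and $r^*(*u)=-*u$.

Let $c_1,\dots,c_g$ be a basis of $H_1(X_n;\Z)$. Choose relative cycles $\gamma_j$ with $\int_{\gamma_j}\sigma_{c_k}=-\delta_{jk}$, and put $a_j=\gamma_j-r\gamma_j$. The $a_j$ have zero intersection with each other, and together with the $c_j$ they form a basis of $H_1(\widehat X_n;\Z)$. Consider the holomorphic forms $\omega_k=\frac i2(u_{c_k}+i*u_{c_k})$, computed on $X_n$. Since $*u_c-\sigma_c$ is the differential of a function vanishing on the boundary,
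\[
\int_{a_j}\omega_k=\delta_{jk},\qquad\int_{c_j}\omega_k=\tfrac12\big(\ai(c_j,c_k)+i\,q_n(c_j,c_k)\big).
\]
Put $b_j=c_j-\sum_{k<j}\ai(c_j,c_k)a_k$. The matrix $\Omega_{jk}=\int_{b_j}\omega_k$ is symmetric with positive imaginary part, so by Riemann's relations the basis $a_j,b_j$ is canonical. For $c=\sum t_jc_j$ we have
\[
\exp\Big(\pi i\sum_{j,k}t_jt_k\Omega_{jk}\Big)=(-1)^{\sum_{j<k}t_jt_k\ai(c_j,c_k)}\,e^{-\pi q_n(c)/2}.
\]
The sign on the right differs from $\varepsilon(c)$ by a character. So $\theta_n$ is a translate of the theta function of $\widehat X_n$, and $A_n$ is the restriction of its Abel map. Let $E_n$ be its prime form, pulled back to $\tX_n$ and written in the coordinate of the disk. This gives (1), and also (2) and (3) for $E_n$ and $A_n$.

\subsection{The Schiffer kernel}
Let $g_n(x,x')\sim-\log|x-x'|$ be the Green function of $X_n$. Extend $h=\partial_{x'}g_n(\cdot,x')$ to the double so that $h\circ r=-h$. Then $\partial h$ is meromorphic, with its only pole at $x'$, and $\int_{a_j}\partial h=\int_{\gamma_j}dh=0$. Comparing singularities, we find
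\[
S_n:=d_xd_{x'}\log E_n=-2\,\partial_x\partial_{x'}g_n\,dx\,dx'.
\]
Up to a constant, this is the Schiffer kernel of $X_n$ \cite{SS54}.

Let $\Pi^0_n$ be the projection onto $\Gamma_{e0}(X_n)$. Let $\alpha,\beta$ be smooth $(0,1)$-forms with compact support in $X_n$, so that $*\alpha=i\alpha$ and $*\beta=i\beta$. By the reproducing property of the Green function, $\Pi^0_n\alpha=df$ with $f(x')=\frac i{2\pi}\int\partial_xg_n(x,x')\,dx\wedge\alpha$. Hence
\begin{equation}\label{eq:schiffer}
4\pi(\Pi_n^0\alpha,\beta)=4\pi i\int\partial f\wedge\beta=S_n[\alpha,\beta].
\end{equation}

\subsection{Passing to the limit}
The projections $\Pi^0_n$ increase to the projection $\Pi^0$ onto $\Gamma_{e0}(X)$. Fix $k$. For $n\ge k$ the difference $S_n-S_k$ is holomorphic on $X_k\times X_k$. By \eqref{eq:schiffer} and the mean value property, it converges locally uniformly as $n\to\infty$. The function $\log(E_n/E_k)$ on $\tX_k\times\tX_k$ is holomorphic and symmetric, and it vanishes on the diagonal. Therefore
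\[
\log\frac{E_n(x,x')}{E_k(x,x')}=-\frac12\int_{x'}^x\!\int_{x'}^x(S_n-S_k).
\]
So the $E_n$ converge locally uniformly to a function $E$ with the same zeros. Properties (2) and (3) pass to the limit, and so does \eqref{eq:schiffer}.

It remains to prove (4). For $u\in\HH$ we have $(u,\alpha)=i\int u\wedge\alpha=\int(dA,u)\wedge\alpha$, so $\Pi\alpha=\int dA\wedge\alpha$. By \eqref{eq:decomp},
\[
(\Pi_X^e\alpha,\beta)=(\alpha,\beta)-(\Pi\alpha,\Pi\beta)-(\Pi^0(*\alpha),*\beta)=(\Pi^0\alpha,\beta)-(\Pi\alpha,\Pi\beta).
\]
Multiplying by $4\pi$ and using the limit of \eqref{eq:schiffer}, we get $4\pi(\Pi^e_X\alpha,\beta)=K_X[\alpha,\beta]$. \qed

\end{document}
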